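\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FG}{\mathcal{F}(\Gamma)}
\newcommand{\db}{\bar{\partial}}
\newcommand{\ddb}{i\partial\bar{\partial}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\cv}{\operatorname{cov.vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Covering genus of orthogonal modular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

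\begin{abstract}
We prove that a curve through a very general point of an orthogonal modular variety of dimension $n\geq 3$ has degree at least a constant times the volume of the variety, the constant depending only on $n$. The same holds for subvarieties of every positive dimension, and the order of growth is optimal. When a low weight cusp form exists, this determines up to constants the least genus of a covering family of curves. For the moduli space of polarized $K3$ surfaces of degree $2d$, that genus has order $d^{10}$.
\end{abstract}

\maketitle

\section{Introduction}\label{sec: intro}

The genus of a congruence modular curve grows in proportion to its area. In higher dimension the usual substitute for large genus is the property of being of general type, which by itself only excludes covering curves of genus $0$ and $1$. In this article we show that for orthogonal modular varieties the analogy goes much further: the genus of covering curves grows in proportion to the volume.

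Let $L$ be a lattice of signature $(2,n)$ with $n\geq 3$, let $\D$ be its Hermitian symmetric domain, and let $\FG=\Gamma\backslash\D$ for a finite-index subgroup $\Gamma$ of ${\rm O}^{+}(L)$. Modular forms of weight $1$ define an ample $\Q$-line bundle $\LL$ on the Baily-Borel compactification. For a subvariety $Y$ of $\FG$ we put $\deg Y=(\LL^{\dim Y}\cdot\bar{Y})$. In particular, $\deg\FG$ is twice the Hirzebruch-Mumford volume of $\Gamma$ (\cite{GHSvol}). Our main result is the following.

\begin{theorem}[\S \ref{ssec: proof}]\label{thm: main}
For each $n\geq 3$ there is a constant $c_n>0$, independent of $L$ and $\Gamma$, such that every irreducible subvariety $Y$ of positive dimension through a very general point of $\FG$ satisfies
\begin{equation*}
\deg Y\geq c_n\deg\FG.
\end{equation*}
\end{theorem}

Complete intersections show that this is optimal up to the constant. It fails for $n=2$, because of products of modular curves. We make no congruence assumption on $\Gamma$, and torsion is allowed.

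To pass from degree to birational invariants we use the low weight cusp form trick of Gritsenko-Hulek-Sankaran \cite{GHS07}, in the form given by Ma \cite{Ma}. For $n\geq 9$, let us call a cusp form of weight $<n$ \textit{admissible} if it satisfies the hypotheses of \cite{Ma} Theorem 1.2: it vanishes on the ramification divisor, and to order $\geq 2$ along the irregular rays of fans chosen as there. Such a form makes $\FG$ of general type. Let $\cv_k(\FG)$ be the infimum of the canonical volumes of (desingularizations of) $k$-dimensional subvarieties through a very general point. For a variety of general type, $\cv_1=2g-2$ where $g$ is the \textit{covering genus}, the least geometric genus of a covering family of curves.

\begin{theorem}[\S \ref{ssec: applications}]\label{thm: volume}
If $\Gamma$ has an admissible cusp form, then
\begin{equation*}
c_n\deg\FG\leq\cv_k(\FG)\leq C_n\deg\FG \qquad (1\leq k\leq n),
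\end{equation*}
where $C_n$ depends only on $n$.
\end{theorem}

We obtain two consequences.

\begin{corollary}\label{cor: K3}
There are absolute constants $c,C>0$ such that, for every $d>61$, the covering genus of the moduli space $\mathcal{F}_{2d}$ of polarized $K3$ surfaces of degree $2d$ lies between $cd^{10}$ and $Cd^{10}$.
\end{corollary}

Thus a very general $K3$ surface of degree $2d$ occurs in a non-isotrivial polarized family over a curve only if the curve has genus $\geq cd^{10}$, however many singular fibers are allowed.

\begin{corollary}\label{cor: quotient}
Varieties of dimension $<n$ that are rationally dominated by some $n$-dimensional $\FG$ have canonical volume bounded in terms of $n$ alone.
\end{corollary}

Earlier lower bounds for the genus of curves on locally symmetric varieties are due to Nadel \cite{Na}, Hwang-To \cite{HT}, Bakker-Tsimerman \cite{BT} and Brunebarbe \cite{Br}. They are expressed in terms of a level, and do not apply to $\mathcal{F}_{2d}$. Indeed $\mathcal{F}_{2d}$ contains subvarieties of bounded degree, such as the unigonal divisor. Bounds linear in the volume are known, via the spectral gap, for the gonality of modular curves \cite{Ab} and for divisors moving in a linear system \cite{BLY}. See \cite{FL} for related waist inequalities, \cite{ABL} for upper bounds on the irrationality of $\mathcal{F}_{2d}$, and \cite{BDELU}, \cite{CCZ} for hypersurfaces and complete intersections. Our $c_n$ is not effective, and we do not obtain the corresponding bound for the covering gonality.

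The proof goes as follows. A curve $Y$ in a covering family has $H^1(Y,K_X|_Y)\neq 0$. If $\deg Y$ is small, a nonzero class is represented by an $(n,1)$-form supported on a set of small relative volume. We show that the norm of such a representative can always be halved, which is absurd. This needs two estimates for $\db$ on small sets, one of them with a singular weight. Both come from a sharp bound for sublevel sets of plurisubharmonic functions, which we deduce from the theorem of Nevo-Zimmer \cite{NZ}. That bound has exponent $n-1$, attained at the $1$-dimensional cusps, and $n-1$ is exactly the codimension of a curve. For this reason we must also classify the extremal functions.

The sections are arranged as follows. In \S \ref{sec: psh} we prepare plurisubharmonic functions, and in \S \ref{sec: sublevel} we bound their sublevel sets. In \S \ref{sec: gap} we prove the unweighted estimate. In \S \ref{sec: two}, which is independent of \S \ref{sec: gap}, we construct positivity on $2$-planes. These are combined in \S \ref{sec: weight} to give the weighted estimate. In \S \ref{sec: curve} we prove the results stated above.

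Throughout the article $n$ is fixed. The letters $c,C$ denote positive constants that may change from line to line and depend only on $n$ and on their subscripts.

\section{Plurisubharmonic functions}\label{sec: psh}

In this section we fix notation and give three constructions. Our reference for pluripotential theory is \cite{GZ}. The group $\Gamma$ is assumed neat until \S \ref{ssec: proof}.

\subsection{Modular varieties}\label{ssec: modular}

Write $X=\FG$. Let $\bar{X}$ be a smooth projective toroidal compactification with boundary $\Delta$, so that $K_{\bar{X}}+\Delta=n\LL$. We choose it to be a normalized blow-up of the Baily-Borel compactification along an ideal supported at the boundary (\cite{AMRT} Chapter IV). Then $\LL-\eps\Delta'$ is ample for small $\eps>0$ and some effective $\Delta'$ with support $\Delta$.

Let $\omega$ be the curvature form of the Petersson metric on $\LL$. We have $\int_Y\omega^k=(2\pi)^k\deg Y$ when $\dim Y=k$ (\cite{Mu}). Integrals of functions are taken against $\omega^n$. We write $|A|$ for the volume of $A\subset X$, and $V=|X|$. On a small coordinate polydisc of $\bar{X}$ we have $\omega=\ddb\varpi$, where $\varpi=-\log({\rm Im}\,Z,{\rm Im}\,Z)$ in a tube domain model. The function $\varpi$ is bounded above there and $|\partial\varpi|_\omega$ is constant. The $\omega$-norm of a smooth $1$-form on $\bar{X}$ has at most logarithmic growth along $\Delta$.

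Balls $B(x,r)$ are always taken in $\D$, and objects on $X$ are lifted to $\D$ when necessary. This makes local estimates uniform in $\Gamma$. They are summed by the identity
\begin{equation*}
\int_{x\in X}\int_{B(x,r)}f=\vol(B(r))\int_Xf.
\end{equation*}
Let $N_RA$ be the $R$-neighborhood of $A$. The identity gives $|N_RA|\leq Ce^{CR}|N_1A|$. Convolution on $\D$ provides cutoff functions on $X$ with uniformly bounded derivatives.

\begin{definition}
An irreducible subvariety $Y\subset X$ of codimension $e$ is \textit{moving} if there are a smooth projective family $\mathcal{Y}$ over an $e$-dimensional polydisc and a holomorphic map $\mathcal{Y}\to\bar{X}$ that sends the central fiber $\mathcal{Y}_0$ birationally onto $\bar{Y}$ and is \'etale at a general point of $\mathcal{Y}_0$.
\end{definition}

Every $Y$ through a very general point is moving. Indeed, desingularizations of all subvarieties fit in countably many smooth families. We remove the images of the non-dominant families and the critical values of the dominant ones, and then cut down the base. For moving $Y$ the Jacobian gives a nonzero map
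\begin{equation}\label{eqn: adjunction}
K_{\bar{X}}|_{\mathcal{Y}_0}\to K_{\mathcal{Y}_0}.
\end{equation}

\subsection{Local estimates}

Let $\PP$ be the convex set of $\omega$-psh functions $u\leq 0$ on $X$ with $u\not\equiv-\infty$. We denote by $\theta_u$ the absolutely continuous part of $\omega+\ddb u$, and by $\lambda_1\leq\cdots\leq\lambda_n$ its eigenvalues. We have $\theta_{\max(u,u')}\geq\theta_u$ a.e.~on $\{u\geq u'\}$. If $u$ is bounded, its Monge-Amp\`ere measure has mass $V$, by integration by parts against cutoffs and the Chern-Levine-Nirenberg inequality. By truncation, and by the same argument on a $k$-dimensional subvariety $Y$ with $u|_Y\not\equiv-\infty$, we get
\begin{equation}\label{eqn: mass}
\int_X\theta_u^n\leq V,\qquad \int_Y\theta_{u|_Y}\wedge\omega^{k-1}\leq\int_Y\omega^k.
\end{equation}

Let $\bar{u}(x)$ be the mean of $|u|$ on $B(x,1)$, and put $E_t(u)=\{\bar{u}>t\}$. Compactness of psh functions gives the Harnack inequality
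\begin{equation}\label{eqn: Harnack}
\bar{u}(x)\leq C_R(1+|u(y)|)\qquad\text{if } d(x,y)\leq R,
\end{equation}
its analogue on smaller balls, and $\int_{B(x,1)}|\nabla u|\leq C(1+\bar{u}(x))$. In particular, $\log(1+\bar{u})$ changes by at most $C(1+d(x,y))$ between $x$ and $y$. We fix $1<t_0<t_1$ so that, for all $u\in\PP$,
\begin{equation*}
u<-1 \text{ on } N_2E_{t_0}(u),\qquad N_2E_{t_1}(u)\subset E_{t_0}(u).
\end{equation*}
The size of $u$ will be measured by
\begin{equation*}
v(u)=|E_{t_0}(u)|,\qquad \NN(u)=\int_X\max(\bar{u}-t_0,0).
\end{equation*}
The functional $\NN$ is convex, its sublevel sets are compact in $L^1_{loc}$, and $v(u/2)\leq\NN(u)$. We also use Skoda's uniform integrability theorem: in a compact family of psh functions, $e^{-cu}$ is locally uniformly integrable for some $c>0$.

\subsection{Three constructions}

\begin{lemma}\label{lem: MA}
Let $\mu$ be a compactly supported measure with bounded density and mass $0<a\leq V/4$. Then there is a bounded $u\in\PP$ with $\theta_u^n\geq\mu$ and $|\{u<0\}|\leq 2a$.
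\end{lemma}

\begin{proof}
Yau's theorem gives a K\"ahler form on $\bar{X}$ in $2\pi c_1(\LL-\eps\Delta')$ with any prescribed smooth volume form of the right mass. Ko{\l}odziej's extension to bounded densities (see \cite{GZ}) gives a positive current in this class with bounded potentials and Monge-Amp\`ere measure $\geq\mu$. On $X$ it is $\omega+\ddb u_0$ with $u_0\to-\infty$ at $\Delta$. After subtracting a constant and truncating near $\Delta$, we may assume that $u_0$ is a bounded element of $\PP$.

Let $u$ be the upper envelope of all bounded elements of $\PP$ with Monge-Amp\`ere measure $\geq\mu$. It is itself such an element. On the open set $\{u<0\}$ its measure equals $\mu$, by solving the Dirichlet problem on small balls. On $\{u=0\}$ its measure is at most that of $\max(u,0)=0$. Hence $V\leq a+|\{u=0\}|$. Finally, a lower bound for the Monge-Amp\`ere measure by a density gives the same lower bound for $\theta_u^n$, by the mixed Monge-Amp\`ere inequality.
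\end{proof}

If $\theta_u^n\geq s\omega^n$ on $B(x,1)$ with $s\geq C$, the Laplacian of $u$ is $\geq cs^{1/n}$ there. The maximum principle then gives
\begin{equation}\label{eqn: depth}
u\leq-cs^{1/n}\quad\text{on } B(x,1/2).
\end{equation}

The next lemma is an equivariant form of Demailly's approximation \cite{De92}.

\begin{lemma}\label{lem: regularize}
For $u\in\PP$ there is $\hat{u}\in\PP$ that vanishes near $X\setminus E_{t_0}(u)$ and satisfies
\begin{equation*}
\hat{u}(x)\leq c\sup_{B(x,r)}u+\log(1/r)\qquad(x\in\D,\ 0<r\leq 1/4).
\end{equation*}
\end{lemma}

\begin{proof}
Fix a large integer $k$ and a small $c_1>0$. Let $U(x)$ be the supremum of $\log\|f(x)\|^2$ over $f\in H^0(\D,\LL^k)$ with $\int_{\D}\|f\|^2e^{-c_1u}\leq 1$. This function is $\Gamma$-invariant and $k\omega$-psh. The mean value inequality gives
\begin{equation*}
U(x)\leq c_1\sup_{B(x,r)}u+C\log(1/r).
\end{equation*}
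If $x\notin E_{t_1}(u)$, Skoda's theorem bounds $\int_{B(x,1)}e^{-c_1u}$, and H\"ormander's theorem with a logarithmic pole at $x$ gives $U(x)\geq-C$. So there is $C_1$ with $U\leq C_1$ everywhere and $U\geq-C_1$ outside $E_{t_1}(u)$.

Take a cutoff $\chi$ equal to $1$ on $N_1E_{t_1}(u)$ and supported in $E_{t_0}(u)$. Put $U'=U$ on $E_{t_1}(u)$ and $U'=\max(U,C_1(1-3\chi))$ elsewhere. Then $U'$ is $C\omega$-psh and $U'\leq U+2C_1$. A small multiple of $U'-C_1$ has the required properties.
\end{proof}

Lelong numbers are normalized so that $\log|z|$ has Lelong number $1$.

\begin{lemma}\label{lem: pole}
Let $Y\neq X$ be moving and $t\geq 1$. There is $\varphi\in\PP$, tending to $-\infty$ at $\Delta$, with Lelong number $\geq t$ along $Y$ and $v(\varphi)\leq C_t\deg Y$.
\end{lemma}

\begin{proof}
Let $B_k$ be the Bergman density of the space of $L^2$ modular forms of weight $k$. Let $B_k'$ be that of the subspace vanishing to order $\geq kt$ along $Y$. Since $\mathcal{Y}_0$ has trivial normal bundle in $\mathcal{Y}$, for large $k$ the codimension of this subspace is
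\begin{equation*}
\int_X(B_k-B_k')\leq C(kt)^{e}\,h^0(\mathcal{Y}_0,\LL^k)\leq C_tk^n\deg Y.
\end{equation*}
On a given compact set we have $B_k\geq ck^n$ for large $k$. Hence $B_k'\geq 1$ there, outside a set of volume $\leq C_t\deg Y$.

On the other hand, $B_k(x)\leq Ck^n\#\{\gamma\in\Gamma: d(x,\gamma x)\leq 2\}$. This count has moderate growth, while a cusp form $F\neq 0$ of some weight $k_0$ decays rapidly. So for a constant $M$ independent of $k$, the function
\begin{equation*}
\varphi=(k+k_0)^{-1}\log\left(\|F\|^2B_k'/Mk^n\right)
\end{equation*}
belongs to $\PP$ and tends to $-\infty$ at $\Delta$. Choose the compact set inside $\{F\neq 0\}$ with complement of volume $\leq\deg Y$. For large $k$ we get $|\{\varphi<-1\}|\leq C_t\deg Y$, and the Lelong number is at least $2kt/(k+k_0)\geq t$.
\end{proof}

\section{Sublevel sets}\label{sec: sublevel}

In this section we bound $|E_t(u)|$ by running a random walk from $E_t(u)$. The idea of applying \cite{NZ} to limits of random walks on $\Gamma\backslash G$ is due to Fr\k{a}czyk-Gelander \cite{FG}; see also \cite{GMSY}.

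\subsection{The random walk}

Let $G={\rm SO}^{+}(2,n)$ and let $K$ be the stabilizer of a point $o\in\D$. Fix a $K$-invariant Euclidean norm on $\R^{2,n}$ and orthonormal vectors $e,e'$ spanning an isotropic plane. There are tube domain coordinates $(\tau,z,\zeta)\in\C\times\C^{n-2}\times\C$ in which $\D$ is defined by
\begin{equation*}
y:={\rm Im}\,\tau>0,\qquad h:={\rm Im}\,\zeta-|{\rm Im}\,z|^2/y>0,
\end{equation*}
with $h(go)=\|g^{-1}(e\wedge e')\|^{-1}$ and $(yh)(go)=\|g^{-1}e\|^{-2}$. Thus $h$ is the height at a $1$-dimensional boundary component.

Let $a\in G$ have two largest singular values $T$ and $T^{1/n}$. Let $m$ be the probability measure on $G$ with density proportional to $\exp(-Cd(go,Kao))$, where $C$ is large. It is symmetric and bi-$K$-invariant, it has all moments, and the logarithm of its density is Lipschitz. Put
\begin{equation*}
\ell_1=\int\log\|ge\|\,dm,\qquad \ell_2=\int\log\|g(e\wedge e')\|\,dm.
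\end{equation*}
Then $\ell_1=\log T+O(1)$ and $\ell_2=(1+1/n)\log T+O(1)$. We fix $T$ so large that
\begin{equation}\label{eqn: ell}
\ell_1<\ell_2<2\ell_1,\qquad (n-1)\ell_2\leq n\ell_1.
\end{equation}

The Furstenberg entropy of an $m$-stationary measure $\nu$ is $\int D(g\nu\|\nu)\,dm(g)$, where $D$ is relative entropy. The quotients of $G$ by maximal parabolic subgroups are the spaces of isotropic lines and of isotropic planes. The Jacobians of $g$ at the base points are $\|ge\|^{-n}$ and $\|g(e\wedge e')\|^{-(n-1)}$, so the entropies are $n\ell_1$ and $(n-1)\ell_2$. Since $G$ is simple of real rank $2$, Theorem 1 of \cite{NZ} says that an ergodic stationary measure is either invariant or has a factor $G/Q$ with $Q$ a proper parabolic subgroup. Entropy decreases under factors and is additive over ergodic components. Therefore
\begin{equation}\label{eqn: NZ}
\text{if $\nu$ has no invariant part, its entropy is at least $(n-1)\ell_2$.}
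\end{equation}

By the \textit{walk from} $A\subset X$ we mean the right $m$-random walk $g_j$ on $\Gamma\backslash G$, with $g_0$ uniformly distributed over $A$. We put $x_j=g_jo$ and lift paths to $\D$.

\begin{proposition}\label{prop: sublevel}
Consider a sequence of data $(X,u,t,A)$ with $u\in\PP$, $A\subset E_t(u)$, $|A|>0$, $t\to\infty$ and $v(u)/V\to 0$. There are integers $N\sim\ell_2^{-1}\log t$ such that the following hold.
\begin{enumerate}
\item $v(u)\geq t^{n-1-o(1)}|A|$.
\item Suppose $v(u)\leq t^{n-1+o(1)}|A|$. Run the walk from $A$ and choose $j$ uniformly in $\{1,\dots,N\}$. Then $u(g_j\,\cdot)/\bar{u}(x_j)$ approaches the set $\{-h\circ k/\bar{h}(o): k\in K\}$ in $L^1_{loc}(\D)$, in probability.
\end{enumerate}
\end{proposition}

Arguing by contradiction and then integrating in $t$, we deduce from (1):

\begin{corollary}\label{cor: sublevel}
There is $\eps_0>0$ such that $v(u)\leq\eps_0V$ implies $|E_t(u)|\leq Ct^{3/2-n}v(u)$ for all $t\geq t_0$, and $\NN(u)\leq Cv(u)$.
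\end{corollary}

\subsection{Entropy}

We prove Proposition \ref{prop: sublevel} (1). Let $d_K(o,go)=\log\|\wedge^2g\|$ be the Kobayashi distance. In the bounded realization centered at $x$, the domain $\D$ is the unit ball of a norm, $d_K(0,w)=\log\frac{1+\|w\|}{1-\|w\|}$, and $\omega$ has a potential between $0$ and $Cd_K(0,\cdot)$. For $x\in A$ we have $u\leq-ct$ on $B(x,1)$. The three circles theorem on the line through $w$, with outer radius $(1+\|w\|)/2$, gives
\begin{equation*}
u(w)\leq-ct\,e^{-d_K(x,w)}+C(1+d_K(x,w)).
\end{equation*}
By the law of large numbers, $d_K(x_0,x_j)/j\to\ell_2$. We can therefore choose $N\sim\ell_2^{-1}\log t$ and $t'\to\infty$ so that
\begin{equation}\label{eqn: stay}
x_0,\dots,x_{N+1}\in E_{t'}(u)\quad\text{with probability } 1-o(1).
\end{equation}

Let $\phi_j$ be the density of $x_j$ and $H_j=-\int\phi_j\log\phi_j$. Let $F$ be $1$ or $1+\bar{u}$. We apply Jensen's inequality to the function $F1_{E_{t_0}(u)}+e^{-Cd(\cdot,A)}$. The second summand has integral $\leq C|N_1A|\leq Cv(u)$. The event $x_{N+1}\notin E_{t_0}(u)$ contributes $o(N)$, by \eqref{eqn: stay} and $\E\,d(x_0,x_{N+1})^2=O(N^2)$. Thus
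\begin{equation}\label{eqn: Gibbs}
H_{N+1}+\E\log F(x_{N+1})\leq\log\int_{E_{t_0}(u)}F+o(N).
\end{equation}
Since $H_1\geq H_0=\log|A|$, assertion (1) follows from the case $F=1$ and the inequality
\begin{equation}\label{eqn: entropy}
\liminf\,(H_{N+1}-H_1)/N\geq(n-1)\ell_2,
\end{equation}
which we now prove. We may pass to subsequences freely.

Put $\phi=N^{-1}\sum_{j=1}^N\phi_j$. Then $\log\phi$ is $C$-Lipschitz. Let $Z$ be the compact space of $C$-Lipschitz functions $z$ on $G$ with $z(1)=0$, on which $G$ acts by $(zg)(g')=z(gg')-z(g)$. Define an equivariant map
\begin{equation*}
\Psi\colon\Gamma\backslash G\to Z,\qquad \Psi(x)(g)=\log(\phi(xg)/\phi(x)).
\end{equation*}
Let $\nu$ be a limit of $\Psi_*\phi$. It is stationary because $\|\phi*m-\phi\|_1\leq 2/N$. For continuous $f$ it satisfies
\begin{equation}\label{eqn: conformal}
\int f(zg)e^{z(g)}\,d\nu=\int f\,d\nu,
\end{equation}
as each $\Psi_*\phi$ does. We have $H_{j+1}-H_j=\int D(\phi_jg\,\|\,\phi_{j+1})\,dm(g)$. Relative entropy is convex and lower semicontinuous, and it decreases under $\Psi$. So the entropy of $\nu$ is at most the left side of \eqref{eqn: entropy}. By \eqref{eqn: NZ} it remains to exclude an invariant part.

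By \eqref{eqn: conformal}, an invariant part can only be an atom at $z=0$. Suppose this atom is present. Take a continuous $f\colon Z\to[0,1]$ with $f(0)=1$, and put $\xi=(f\circ\Psi)\sqrt{\phi}\in L^2(\Gamma\backslash G)$. Then $\lim\|\xi\|^2\geq\nu(\{0\})$ and
\begin{equation*}
\lim\|\xi(\cdot\,g)-\xi\|^2=\int|f(zg)e^{z(g)/2}-f(z)|^2\,d\nu.
\end{equation*}
The right side tends to $0$, locally uniformly in $g$, as the support of $f$ shrinks to $\{0\}$. By \eqref{eqn: stay}, $\xi$ concentrates on a set of volume $o(V)$, so it is asymptotically orthogonal to the constants. This contradicts property (T) of $G$. \qed

\subsection{The extremal case}

We prove Proposition \ref{prop: sublevel} (2). By Corollary \ref{cor: sublevel}, $\int_{E_{t_0}(u)}(1+\bar{u})\leq Cv(u)$. So \eqref{eqn: Gibbs}, \eqref{eqn: entropy} and the assumption give $\E\log(1+\bar{u}(x_{N+1}))=o(N)$. At the start of the walk, $\E\log(1+\bar{u}(x_1))\geq\log t-C$.

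Let $\nu'$ be a limit law of $u(g_j\,\cdot)/\bar{u}(x_j)$. By \eqref{eqn: stay} it lives on the compact space of negative psh functions $f$ on $\D$ with $\bar{f}(o)=1$. It is stationary for the action $f\mapsto f(g\,\cdot)/\bar{f}(go)$. Telescoping, with \eqref{eqn: Harnack} for domination, we obtain
\begin{equation}\label{eqn: drift}
\iint\log\bar{f}(go)\,dm(g)\,d\nu'(f)\leq-\ell_2.
\end{equation}
Let $P$ be the stabilizer of the flag $\R e\subset\langle e,e'\rangle$. By Furstenberg's theorem (\cite{Fu}, \cite{NZ}), $\nu'$ is the $K$-average of a $P$-invariant measure $\lambda$. The map $p\mapsto\int\log\bar{f}(po)\,d\lambda$ is a homomorphism $P\to\R$, so it equals $\alpha\log h(po)+\beta\log y(po)$ for some $\alpha,\beta$. Since $G=PK$, \eqref{eqn: drift} reads
\begin{equation}\label{eqn: drift2}
(\alpha+\beta)(2\ell_1-\ell_2)+2\alpha(\ell_2-\ell_1)\geq\ell_2.
\end{equation}

By $P$-invariance, the function $F=\int\log|f|\,d\lambda$ on $\D$ equals $\alpha\log h+\beta\log y$ up to a constant. Plurisubharmonicity of $f$ says that $-\ddb\log|f|\geq i\partial\log|f|\wedge\db\log|f|$. Averaging this, we get
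\begin{equation*}
-\ddb F-i\partial F\wedge\db F\geq\int i\partial(\log|f|-F)\wedge\db(\log|f|-F)\,d\lambda\geq 0.
\end{equation*}
In the direction $\partial_\zeta$ this gives $\alpha^2\leq\alpha$. In the direction ${\rm Im}(\tau,z,\zeta)$ it gives $(\alpha+\beta)^2\leq\alpha+\beta$. Then \eqref{eqn: ell} and \eqref{eqn: drift2} force $\alpha=1$ and $\beta=0$.

The left side now vanishes on $\partial_\zeta$. So $\lambda$-almost every $f$ has the form $-b(\tau,z)h$. As $f$ is psh and $f_{\zeta\bar{\zeta}}=0$, we have $\db f_\zeta=0$. Hence the real function $b$ is holomorphic, and so constant. \qed

\section{Forms with small support}\label{sec: gap}

In this section we prove the unweighted estimate. For a form $\beta$ we write $Q(\beta)=\|\db\beta\|^2+\|\db^*\beta\|^2$.

\begin{proposition}\label{prop: gap}
There is $\eps_1>0$ such that $\|\beta\|^2\leq CQ(\beta)$ for every $L^2$ form $\beta$ of type $(n,1)$ or $(n,2)$ with $|N_1({\rm supp}\,\beta)|\leq\eps_1V$.
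\end{proposition}

Since $X$ is complete, we may assume $\beta$ smooth with compact support. Then $\gamma=*\beta$ is a $(p,0)$-form with $p<n$, and $Q(\beta)=\|\db\gamma\|^2\geq\|\partial\gamma\|^2$. Suppose the proposition is false. Then for every $\eps>0$ there are $X$ and $\gamma\neq 0$ with $\|d\gamma\|\leq\eps\|\gamma\|$ and $|N_1({\rm supp}\,\gamma)|\leq\eps V$. We let a parameter $s$ tend to infinity, and for each $s$ we take such a $\gamma$ with $\eps$ as small as we please in terms of $s$.

\subsection{Localization}

Replace $\gamma$ by $f(\sqrt{\Box})\gamma$, where $f$ is even, $f(0)=1$, and $\hat{f}$ is smooth with small compact support. By finite propagation speed the new support has volume $\leq\eps V$. Let $\rho$ be a large multiple of the convolution of the old $|\gamma|^2+\eps^{-2}|d\gamma|^2$ with $m$. Then $\log\rho$ is $C$-Lipschitz, $\rho\to 0$ at $\Delta$, and the new $\gamma$ satisfies
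\begin{equation*}
|\gamma|^2+\eps^{-2}|d\gamma|^2\leq\rho,\qquad\int\rho\leq C\|\gamma\|^2.
\end{equation*}
The set $\{|\gamma|^2\geq c\rho\}$ carries a fixed fraction of $\int\rho$. Consider the rescalings $(e^{x/2}\gamma,e^x\rho)$ and average over $x\in\R$. We find one for which the set
\begin{equation*}
A=\{|\gamma|^2\geq c\rho,\ 1<\rho\leq 2\}
\end{equation*}
has $0<|A|\leq\eps V$ and
\begin{equation}\label{eqn: level}
\int e^{-|\log\rho|/l}\rho\leq Cl|A|\qquad\text{for } l=\log s\text{ and } l=s^2.
\end{equation}
In particular, $|\{\rho>s^a\}|\leq C_as^{-a}|A|\log s$ for every $a\in\R$, and $|N_1A|\leq C|A|\log s$.

Put $\chi_0=e^{-|\log\rho|/2s^2}$ and $T=i^{p^2}\gamma\wedge\bar{\gamma}\wedge\omega^{n-p-1}$. Let $u\in\PP$ with $u\geq-M$, where $1\leq M\leq s^4$. Let $0\leq\chi\leq\chi_0$ be in $W^{1,2}_{loc}$. We test $(\omega+\ddb u)\wedge T$ against $\chi^2(u+2M)$, integrate by parts, and use the Cauchy-Schwarz inequality. This gives
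\begin{multline}\label{eqn: energy}
M\int\chi^2\theta_u\wedge T+\|\chi\,\partial u\wedge\gamma\|^2\\
\leq C\left(M\|\chi\gamma\|^2+M^2\|\partial\chi\wedge\gamma\|^2+|A|\right).
\end{multline}
The term containing $\partial T$ is at most $C\eps M^2\int\chi_0^2\rho$, and has been absorbed in $|A|$.

By Lemma \ref{lem: MA}, \eqref{eqn: depth} and truncation, there are functions $\psi_\pm$ with values in $[-1,0]$ and $s^4\psi_\pm\in\PP$ such that
\begin{itemize}
\item $\psi_-=-1$ on $\{\rho>s^{-1}\}$, and $|\{\psi_-<0\}|\leq Cs^{4n+1}|A|\log s$;
\item $\psi_+=-1$ on $\{\rho>s^{4n+1}\}$, and $|\{\psi_+<0\}|\leq Cs^{-1}|A|\log s$.
\end{itemize}
By \eqref{eqn: level} we have $\|\chi_0\gamma\|^2\leq Cs^2|A|$ and $\|\partial\chi_0\wedge\gamma\|^2\leq Cs^{-2}|A|$. So \eqref{eqn: energy} with $\chi=\chi_0$ and $M=s^4$ gives $\|\chi_0\partial\psi_\pm\wedge\gamma\|^2\leq Cs^{-2}|A|$.

From now on let $\chi=\chi_0|\psi_-|(1+\psi_+)$. Then $\|\partial\chi\wedge\gamma\|^2\leq Cs^{-2}|A|$. Splitting the integral at $\rho=s^{-4n-1}$, we find $\|\chi\gamma\|^2\leq C|A|\log s$. Moreover $\chi\geq 1/2$ where $s^{-1}<\rho<s$ and $\psi_+=0$. For $M\leq s^2$, \eqref{eqn: energy} becomes
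\begin{equation}\label{eqn: energy2}
\int\chi^2\theta_u\wedge T\leq C|A|\log s,\qquad\|\chi\,\partial u\wedge\gamma\|^2\leq CM|A|\log s.
\end{equation}

\subsection{An extremal function}

Apply Lemma \ref{lem: MA} to $s1_{N_1A}\omega^n$, and truncate the result at $-s^2$ to obtain $u$. Then $v(u)\leq Cs|A|\log s$, and $\bar{u}\geq cs^{1/n}$ on $A$. Outside a subset of $A$ of volume $o(|A|)$ we have
\begin{equation*}
\bar{u}\leq s,\qquad|u|\leq\bar{u}\log^2s,\qquad\lambda_1\leq\log^2s.
\end{equation*}
These follow respectively from Corollary \ref{cor: sublevel}, from $\int_A|u|/\bar{u}\leq C|N_1A|$, and from \eqref{eqn: energy2}. Choose a subset $A'$ of these points with $|A'|\geq c|A|/\log s$ on which $t<\bar{u}\leq 2t$, where $cs^{1/n}\leq t\leq s$.

On $A'$ we have $\lambda_2\cdots\lambda_n\geq s/\log^2s$. The Chern-Levine-Nirenberg inequality for $\max(u,-2t\log^2s)$ gives
\begin{equation*}
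\frac{s|A'|}{\log^2s}\leq C\int_{A'}\theta_u^{n-1}\wedge\omega\leq C(t\log^2s)^{n-1}|N_1A|.
\end{equation*}
Hence $v(u)\leq t^{n-1+o(1)}|A'|$, and Proposition \ref{prop: sublevel} (2) applies to $(X,u,t,A')$.

\subsection{Proof of Proposition \ref{prop: gap}}

Run the walk from $A'$ and choose $j$ uniformly in $\{1,\dots,J\}$, where $J=[\delta\log s]$ and $\delta$ is a small constant. These times are a positive proportion of $\{1,\dots,N\}$, so the conclusion of Proposition \ref{prop: sublevel} (2) still holds.

With probability $1-o(1)$, both $\bar{u}/t$ and $\rho$ lie between $s^{-C_1\delta}$ and $s^{C_1\delta}$ on $B=B(x_j,1)$, for a constant $C_1$. Put $M=ts^{2C_1\delta}$ and $f=\max(u,-M)/\bar{u}(x_j)$. The density of $x_j$ is at most $1/|A'|$. By \eqref{eqn: energy2} and Markov's inequality, for small $\delta$ we have
\begin{equation}\label{eqn: basic}
\|\chi\,\partial f\wedge\gamma\|_{L^2(B)}\leq s^{-1/3n},\qquad\vol(B\cap\{\chi<1/2\})=o(1)
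\end{equation}
with probability $1-o(1)$.

Next we control the direction of $\gamma$. Fix $x_0\in A'$. Since $\eps$ is small, a normal family argument gives a holomorphic $p$-form $\gamma_0$ on $\D$ with $|\gamma_0|^2\leq Ce^{Cd(x_0,\cdot)}$ and $|\gamma-\gamma_0|\leq 1/s$ on $B(x_0,\log s)$. The function $F=\log|\gamma_0|^2$ is $C\omega$-psh and $F(x_0)\geq-C$. Since $m$ is invariant under the central circle of $K$, we have $F*m-F\geq-C$ everywhere. Together with the upper bound for $F$, this yields $\E|F(x_i)|\leq CJ$ for $i\leq J+1$. Telescoping gives $\E(F*m-F)(x_j)\leq C$. Thus with probability $\geq 1/2$,
\begin{equation}\label{eqn: direction}
\int_B|F|\leq C\delta\log s,\qquad(F*m-F)(x_j)\leq C.
\end{equation}

For each large $s$ we choose a path and a time with all these properties. We move $x_j$ to $o$ in such a way that, along a subsequence, $f$ converges to a negative multiple of $h$. Then $\partial f$ converges in $L^1_{loc}$ as well. Work in the coordinates of the bounded realization, on a small fixed ball $B'\subset B$ around $o$. Let $\Pi_s$ be the Euclidean orthogonal projection of $\wedge^p\C^n$ onto the line spanned by $\gamma_0$.

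By Jensen's formula, the second inequality in \eqref{eqn: direction} bounds the Laplacian mass of $\log|\gamma_0|_{Eucl}^2$ on $B'$. This bounds the energy of $\Pi_s$. So along a subsequence $\Pi_s\to\Pi$, weakly in $W^{1,2}(B')$ and almost everywhere. The limit is a field of rank $1$ projections. It satisfies
\begin{equation*}
(1-\Pi)\,\db\Pi=0,
\end{equation*}
because each $\Pi_s$ does. If $\delta$ is small, the first inequality in \eqref{eqn: direction} gives $|\gamma_0|\geq s^{-1/4n}$ on half of $B'$. Then \eqref{eqn: basic} shows that $\partial h\wedge\Pi=0$ on a set of positive measure.

Derivatives of a Sobolev function vanish a.e.~on its zero set. Differentiating repeatedly and using $\db\Pi=\Pi\,\db\Pi$, we get $\partial(\db^{I}h)\wedge\Pi=0$ a.e.~on this set, for every antiholomorphic multi-index $I$. But the covectors
\begin{equation*}
\partial h,\quad\partial h_{\bar{z}_1},\ \dots,\ \partial h_{\bar{z}_{n-2}},\quad\partial h_{\bar{z}_1\bar{z}_1}
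\end{equation*}
form a basis at every point: the last is a multiple of $d\tau$, the middle ones then give the $dz_i$, and the first gives $d\zeta$. As $p<n$, this forces $\Pi=0$ on that set, a contradiction. \qed

\section{Positivity on $2$-planes}\label{sec: two}

In this section we construct functions for which $\lambda_2$ is large. Testing against a solution of a Monge-Amp\`ere equation, and then applying duality as we do in \S \ref{sec: weight}, follows the method of Chiose and Popovici (see \cite{Po}).

\subsection{Construction}

\begin{proposition}\label{prop: two}
There is $\eps_2>0$, and for each $\Lambda\geq 1$ there is $t=t(\Lambda)$, with the following property. Let $g\in\PP$, $a>0$ and $v(g)\leq a\leq\eps_2V$. Let $\mu$ be a compactly supported probability measure on $X$ which is an average of uniform measures on balls $B(x,r)$. Suppose that the radii are bounded below, that $r\leq 1/4$, and that $g\leq t\log r$ on each $B(x,2r)$. Then there is $u\in\PP$ with
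\begin{equation*}
\NN(u)\leq Ca,\qquad\mu(\{\lambda_2\geq\Lambda\})\geq 3/4.
\end{equation*}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem: MA} to $a\mu$ to get $u'$, and put $u=(g+u')/2$. Then $\theta_u^n\geq 2^{-n}a\mu$, and $\NN(u)\leq Ca$ by Corollary \ref{cor: sublevel}. Let $U$ be the function attached by Lemma \ref{lem: regularize} to $C_1u/t$, where $C_1$ is a large constant. Corollary \ref{cor: sublevel}, applied to $u/2$, gives
\begin{equation*}
v(C_1u/t)\leq Ct^{3/2-n}a.
\end{equation*}

Take one of the balls and put $S=\inf_{B(x,2r)}|u|$, so that $S\geq\frac{t}{2}\log(1/r)$. On $B(x,r)$ we have $U\leq-(cC_1-2)S/t$. By the Harnack inequality, $u\geq-CS$ on $7/8$ of $B(x,r)$. So if $C_1$ is large, the set $\Omega=\{U<u/t\}$ has $\mu(\Omega)\geq 7/8$.

The function $\max(U,u/t)$ equals $u/t$ on $\Omega$ and vanishes near $X\setminus E_{t_0}(C_1u/t)$. Hence \eqref{eqn: mass} gives
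\begin{equation*}
\int_\Omega\left((1-1/t)\omega+\theta_u/t\right)^n\leq v(C_1u/t).
\end{equation*}
Where $\lambda_2<\Lambda$, the integrand is at least $ct^{2-n}\lambda_3\cdots\lambda_n\,\omega^n\geq ct^{2-n}\Lambda^{-2}a\mu$. Therefore $\mu(\Omega\cap\{\lambda_2<\Lambda\})\leq C\Lambda^2t^{-1/2}$, which is at most $1/8$ for large $t$.
\end{proof}

\subsection{Poles along moving subvarieties}

\begin{corollary}\label{cor: Lelong}
There is $\nu_0$ such that no $g\in\PP$ with $v(g)\leq\eps_2V$ has Lelong number $\geq\nu_0$ along a moving subvariety of dimension $\geq 2$.
\end{corollary}

\begin{proof}
Put $\Lambda=4n$ and $\nu_0=3t(\Lambda)$. Suppose $Y$ is such a subvariety, of dimension $k$. Choose a smoothly bounded compact region in the smooth locus of $Y$ which carries $9/10$ of its volume and along which $\mathcal{Y}\to\bar{X}$ is \'etale. Transport this region to the fibers $\mathcal{Y}_b$ with $|b|<r$. Let $\mu_r$ be the normalized average over $b$ of the measures $\omega^k$ on these regions.

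As $r\to 0$, averaging $\mu_r$ over balls of radius $r^2$ changes it by $o(1)$ in total variation. On the doubled balls we have $g\leq t(\Lambda)\log r^2$ for small $r$. So Proposition \ref{prop: two} gives $u$ with $\mu_r(\{\lambda_2\geq\Lambda\})\geq 2/3$. The trace of $\theta_u$ on a $k$-plane is at least $\lambda_2$. By Fubini's theorem, some $b$ satisfies
\begin{equation*}
\int_{\mathcal{Y}_b}\theta_{u|_{\mathcal{Y}_b}}\wedge\omega^{k-1}\geq\frac{\Lambda}{2k}\int_{\mathcal{Y}_b}\omega^k.
\end{equation*}
This contradicts \eqref{eqn: mass}.
\end{proof}

\section{The weighted estimate}\label{sec: weight}

In this section we solve $\db$ approximately in bidegree $(n,2)$, for a weight that has poles and slightly negative curvature. We correct the weight by Proposition \ref{prop: two}. The correction has singularities of its own, so it is chosen by a fixed point argument.

For $W\in\PP$ we write $\|\beta\|_W^2=\int|\beta|^2e^{-c_0W}$, where $c_0<1$ is a small constant, and denote the corresponding space by $L^2_W$. The theorems of Skoda and Sobolev on unit balls give
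\begin{equation}\label{eqn: shallow}
\int_{X\setminus E_{t_1}(W)}|\beta|^2e^{-c_0W}\leq C\left(\|\beta\|^2+Q(\beta)\right).
\end{equation}

\begin{proposition}\label{prop: weight}
Let $\kappa>0$ be sufficiently small in terms of $n$, and let $R\geq 1$. Let $\varphi\in\PP$ tend to $-\infty$ at $\Delta$. Suppose $\NN(\varphi)\leq b$, where $b>0$ and $b/V$ is sufficiently small in terms of $n$ and $R$. Then there is $\Phi\in\PP$ with $\NN(\Phi)\leq b$ such that $W=\kappa(\varphi+\Phi)$ has the following property. Every $\db$-closed $(n,2)$-form $\xi\in L^2_W$ supported in $N_1E_{t_1}(W)$ can be written as
\begin{equation*}
\xi=\db w+\xi',\qquad\|w\|_W+R\|\xi'\|_W\leq C_\kappa\|\xi\|_W.
\end{equation*}
\end{proposition}

\subsection{Choice of the weight}

For $W\in\PP$ put
\begin{equation*}
r(x)=r_W(x)=\sup_y\left(e^{W(y)}-d(x,y)\right).
\end{equation*}
This function is $1$-Lipschitz and $e^W\leq r\leq 1$. By Hartogs' lemma it depends continuously on $W\in L^1_{loc}$. Let $M(\varrho)=\sup_{B(x,\varrho)}W$. We have $M(\varrho)\leq\log(r(x)+\varrho)$ for all $\varrho$. If $r(x)>0$ and $y$ attains the supremum, then $M(\varrho_0)\geq\log\varrho_0$ for $\varrho_0=r(x)+d(x,y)$. The three circles theorem therefore gives
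\begin{equation}\label{eqn: doubling}
M(2\varrho)\leq M(\varrho)+C\qquad(0<\varrho\leq r(x)).
\end{equation}

For a real $(1,1)$-form $\sigma$ and an $(n,2)$-form $\alpha$, let $\sigma(\alpha)$ be the curvature term in the Bochner-Kodaira formula. It is at least $|\alpha|^2$ times the sum of the two smallest eigenvalues of $\sigma$. Let $\eta>0$ be a small constant, to be fixed before $\kappa$, and put $\Lambda=\eta^{-2}$.

\begin{lemma}\label{lem: fixed}
There are $\Phi\in\PP$ with $\NN(\Phi)\leq b$ and a measurable form $\sigma$ with $0\leq\sigma\leq 2\Lambda\omega$ and $\sigma\leq\theta_\Phi$, such that for $W=\kappa(\varphi+\Phi)$
\begin{equation}\label{eqn: constraint}
\text{the mean of $\sigma(\alpha)$ over $B(x,\eta r_W(x))$ is at least $\Lambda$.}
\end{equation}
Here $x$ is any point of $E_{t_0}(W)$ with $r_W(x)>0$, and $\alpha$ is any unit $(n,2)$-form that is parallel along the geodesics from $x$.
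\end{lemma}

\begin{proof}
Let $\mathcal{C}$ be the set of pairs $(\Phi,\sigma)$ satisfying all the conditions except \eqref{eqn: constraint}. It is convex, and compact for the $L^1_{loc}$ and weak-$*$ topologies. To a pair in $\mathcal{C}$, with weight $W$, we assign the set of $(\Phi',\sigma')\in\mathcal{C}$ such that $\sigma'$ satisfies \eqref{eqn: constraint} for this $W$. The values are convex. The graph is closed, because $\bar{W}(x)$ and $r_W(x)$ are continuous in $W$. By the Kakutani-Fan-Glicksberg theorem it suffices to show that the values are nonempty. By the minimax theorem, it suffices to satisfy each finite convex combination of the conditions \eqref{eqn: constraint}.

Let $\mu$ be the corresponding combination of uniform measures. On $B(x,2\eta r(x))$ we have $W<-1$ and $W\leq\log 2r(x)$. So for some $t'$ depending only on $n$ and $\eta$, the function $g=t'W$ satisfies $g\leq t(2\Lambda)\log(\eta r(x))$ there. If $4t'\kappa\leq 1$, then $g\in\PP$ and $v(g)\leq 4t'\kappa b$. Proposition \ref{prop: two} gives $\Phi'$ with $\lambda_2\geq 2\Lambda$ on $3/4$ of $\mu$ and $\NN(\Phi')\leq Ct'\kappa b$. The last quantity is at most $b$ for small $\kappa$. We obtain $\sigma'$ by truncating the eigenvalues of $\theta_{\Phi'}$ at $2\Lambda$.
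\end{proof}

\subsection{Proof of Proposition \ref{prop: weight}}

Take $W,\sigma$ from Lemma \ref{lem: fixed} and put $A=E_{t_1}(W)$. Since $|N_1A|\leq v(W)\leq b$, Proposition \ref{prop: gap} applies to forms supported in $N_{R+5}A$. Let $\alpha$ be a smooth $(n,2)$-form with compact support in this set, and let $\gamma=*\alpha$.

Put $W^*(x)=\sup_{B(x,r(x)/2)}W$. By \eqref{eqn: doubling}, it varies by $O(1)$ on $B(x,r(x)/4)$. Let $x\in E_{t_0}(W)$ with $r=r(x)>0$, and write $\langle\,\cdot\,\rangle$ for the mean over $B(x,\eta r)$. If $c_0$ is small, \eqref{eqn: doubling} and Skoda's theorem give $\langle e^{-nc_0W}\rangle^{1/n}\leq C\eta^{-1}e^{-c_0W^*(x)}$. Sobolev's inequality then gives
\begin{equation*}
\langle|\gamma|^2e^{-c_0W}\rangle\leq C\eta^{-1}e^{-c_0W^*(x)}\langle|\gamma|^2+\eta^2r^2|\nabla\gamma|^2\rangle.
\end{equation*}
Poincar\'e's inequality, \eqref{eqn: constraint} and $\sigma\leq 2\Lambda\omega$ give
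\begin{equation*}
\langle|\gamma|^2\rangle\leq C\eta^2\langle\sigma(\alpha)+|\gamma|^2+r^2|\nabla\gamma|^2\rangle.
\end{equation*}
We combine these and integrate over $x$. The term $r^2|\nabla\gamma|^2$ is controlled by $|\gamma|^2+|\db\gamma|^2$, by the interior estimate on the balls $B(x,r/4)$. Thus for each compact $Z\subset\{r>0\}$ there is a compact $Z'\subset\{r>0\}$ such that
\begin{equation}\label{eqn: deep}
\int_{A\cap Z}|\gamma|^2e^{-c_0W}\leq C\eta\int_{Z'}\left(\sigma(\alpha)+|\gamma|^2+|\db\gamma|^2\right)e^{-c_0W^*}.
\end{equation}

The functions $\max(W,-j)$ are bounded and are constant near $\Delta$. We apply the regularization of \cite{De82} Th\'eor\`eme 9.1 to them and take a diagonal sequence. This gives smooth $W_j$ with $W\leq W_j\leq 1$, converging to $W$ a.e., such that
\begin{equation*}
\ddb W_j\geq\kappa(\sigma-2\omega)-\epsilon_j\omega,
\end{equation*}
where the functions $\epsilon_j\geq 0$ are uniformly bounded and tend to $0$ a.e. We use the subscript $j$ for the weight $e^{-c_0W_j}$.

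By Hartogs' lemma, $W_j\leq W^*+1$ on $Z'$ for large $j$. So we may replace $W^*$ by $W_j$ in \eqref{eqn: deep}, with $Z=Z_j$ slowly exhausting the set $\{r>0\}$, which has full measure. On $X\setminus A$ we use \eqref{eqn: shallow} and Proposition \ref{prop: gap}. If $\eta$ is small enough, the result is
\begin{equation*}
\int\sigma(\alpha)e^{-c_0W_j}\geq 5\|\alpha\|_j^2-C\|\db\gamma\|_j^2-6\|1_{X\setminus Z_j}\alpha\|_j^2.
\end{equation*}
We insert this in the Bochner-Kodaira identity (see \cite{Be})
\begin{equation*}
Q_j(\alpha)=\|\db\gamma\|_j^2+c_0\int(\ddb W_j)(\alpha)\,e^{-c_0W_j}.
\end{equation*}
Since $\omega(\alpha)=2|\alpha|^2$, for small $\kappa$ we obtain
\begin{equation*}
c_0\kappa\|\alpha\|_j^2\leq Q_j(\alpha)+\|\pi_j\alpha\|_j^2,
\end{equation*}
where the functions $\pi_j$ are uniformly bounded and tend to $0$ a.e.

Let $\chi_R$ be a cutoff equal to $1$ on $N_2A$, supported in $N_{R+5}A$, with gradient $\leq C/R$. Let $P_j$ be the orthogonal projection onto $\ker\db$. For an arbitrary test form $\alpha$ we have $\langle\xi,\alpha\rangle_j=\langle\xi,\chi_RP_j\alpha\rangle_j$. By completeness the last estimate applies to $\chi_RP_j\alpha$, so
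\begin{equation*}
|\langle\xi,\alpha\rangle_j|\leq C_\kappa\|\xi\|_W\left(\|\db^*_j\alpha\|_j+R^{-1}\|\alpha\|_j+\|\pi_jP_j\alpha\|_j\right).
\end{equation*}
The Hahn-Banach theorem gives $\xi=\db w_j+\xi_j'+P_j(\pi_jh_j)$, where $\|w_j\|_j$, $R\|\xi_j'\|_j$ and $\|h_j\|_j$ are at most $C_\kappa\|\xi\|_W$. Pass to weak limits $w,\xi',\xi''\in L^2_W$ of $w_j$, $\xi_j'$ and $P_j(\pi_jh_j)$. The form $\xi''$ is closed, so
\begin{equation*}
\|\xi''\|_W^2=\lim\langle P_j(\pi_jh_j),\xi''\rangle_j=\lim\langle h_j,\pi_j\xi''\rangle_j=0
\end{equation*}
by dominated convergence. Hence $\xi=\db w+\xi'$, with the required bounds. \qed

\section{Curves and canonical forms}\label{sec: curve}

In this section we prove the results stated in \S \ref{sec: intro}.

\subsection{The trace}\label{ssec: trace}

Let $Y$ be a moving curve. Let $W\in\PP$ satisfy $\ddb W\geq-2\kappa\omega$ with $\kappa$ small. Assume the following:
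\begin{enumerate}
\item $W\to-\infty$ at $\Delta$.
\item $c_0W$ has Lelong number $\geq 2n$ along $Y$.
\item $Y$ is an irreducible component of the non-integrability locus of $e^{-c_0W}$ in $X$.
\end{enumerate}
Put $A=E_{t_1}(W)$. By (1) and (2), $A\cup\Delta$ is a neighborhood of $\bar{Y}$ in $\bar{X}$. Let $\mathcal{Z}$ be the space of $(n,1)$-forms on $X$ with finite norm
\begin{equation*}
\|\beta\|_{\mathcal{Z}}=\|\beta\|+\|\db\beta\|_W.
\end{equation*}

\begin{lemma}\label{lem: trace}
There is a bounded linear functional $\tr$ on $\mathcal{Z}$ that vanishes on $\mathcal{Z}\cap L^2_W$ and on $\mathcal{Z}\cap\db L^2$, and is nonzero on some form supported in $A$.
\end{lemma}

\begin{proof}
Cover $\bar{X}$ by finitely many small coordinate polydiscs $U_i$, so that those meeting $\bar{Y}$ are relatively compact in $A\cup\Delta$. The sets $U_i\cap X$ and their intersections are Stein, and $\omega$ has a potential with bounded gradient on them. So $\db$ can be solved there with bounds, for $(n,q)$-forms with $q\geq 1$, in both $L^2$ and $L^2_W$. This is the estimate of Donnelly-Fefferman \cite{DF}, in the weighted form given by the argument of \cite{BC}.

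For $\beta\in\mathcal{Z}$ we solve successively
\begin{equation*}
\db w_i=\db\beta,\qquad\db g_i=\beta-w_i,\qquad\db g_{ij}=w_i-w_j,
\end{equation*}
with $w_i,g_{ij}\in L^2_W$ and $g_i\in L^2$. The $n$-forms $f_{ij}=g_i-g_j+g_{ij}$ are holomorphic and $L^2$, so they extend across $\Delta$. By (2), holomorphic forms in $L^2_W$ vanish on $Y$. Hence $(f_{ij})$ defines a class in $H^1(\bar{Y},K_{\bar{X}}|_{\bar{Y}})$. This class is independent of the choices and continuous in $\beta$. Let $\tr(\beta)$ be its image in $H^1(\mathcal{Y}_0,K_{\mathcal{Y}_0})=\C$ under \eqref{eqn: adjunction}. The two vanishing statements are clear from the construction.

Let $\mathcal{J}$ be the product of $\mathcal{O}(-\Delta)$ and the multiplier ideal on $\bar{X}$ of the local psh functions $c_0(W+2\kappa\varpi)$. By \S \ref{ssec: modular}, the product of a smooth $(0,q)$-form and a local section of $K_{\bar{X}}\otimes\mathcal{J}$ lies locally in $L^2_W$. Let $\mathcal{G}\subset\mathcal{O}/\mathcal{J}$ be the subsheaf of sections supported on $\bar{Y}$. By (3), the map from $K_{\bar{X}}\otimes\mathcal{G}$ to the direct image of $K_{\mathcal{Y}_0}$ is generically surjective. Both sheaves are supported on a curve, so this map is surjective on $H^1$.

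Take a cocycle of $K_{\bar{X}}\otimes\mathcal{G}$ with nonzero image. Lift it to holomorphic $n$-forms $f_{ij}$, taken to be zero when $U_i\cap U_j$ misses $\bar{Y}$. With a partition of unity $\chi_i$ on $\bar{X}$, put $g_i=\sum_j\chi_jf_{ij}$ and $\beta=\sum_i\chi_i\db g_i$. After slightly shrinking the cover, $g_i-g_j-f_{ij}$, $\beta-\db g_i$ and $\db\beta$ all lie in $L^2_W$. Thus $\beta\in\mathcal{Z}$ is supported in $A$, and $\tr(\beta)\neq 0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}\label{ssec: proof}

If we pass to a neat subgroup and to a component of the inverse image of $Y$, the ratio $\deg Y/\deg\FG$ does not increase. So we may assume that $\Gamma$ is neat and $Y\neq X$ is moving. We suppose that $\deg Y/V$ is sufficiently small in terms of $n$, and derive a contradiction. When $\dim Y\geq 2$, Lemma \ref{lem: pole} with $t=\nu_0$ contradicts Corollary \ref{cor: Lelong}.

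Now let $Y$ be a curve. Fix $\kappa\leq 1/(2\nu_0)$ small enough for Proposition \ref{prop: weight} and Lemma \ref{lem: trace}. It depends only on $n$. Let $R$ be a large constant. Lemma \ref{lem: pole} and Corollary \ref{cor: sublevel} give $\varphi$ with Lelong number $\geq 2n/(c_0\kappa)$ along $Y$ and $\NN(\varphi)\leq b:=C\deg Y$. Let $W=\kappa(\varphi+\Phi)$ be given by Proposition \ref{prop: weight}.

Conditions (1) and (2) of \S \ref{ssec: trace} hold. To check (3), let $Y'\supset Y$ be a component of the non-integrability locus. It passes through a very general point, so it is moving. By Skoda's lemma, $c_0W$ has Lelong number $\geq 2$ along $Y'$. Then $(\varphi+\Phi)/4$ has Lelong number $\geq\nu_0$ along $Y'$, while $v((\varphi+\Phi)/4)\leq b$. Corollary \ref{cor: Lelong} shows that $Y'=Y$.

Let $\beta\in\mathcal{Z}$ be supported in $N_1A$, with $\|\beta\|_{\mathcal{Z}}=1$. We modify it in three steps, without changing its trace.

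First, apply Proposition \ref{prop: weight} to $\xi=\db\beta$ and put $\beta_1=\beta-w$. Then $\|\beta_1\|\leq C$ and $\|\db\beta_1\|_W\leq C/R$.

Second, using the unweighted Laplacian $\Box$, put
\begin{equation*}
\beta_2=\beta_1-\db\db^*(\Box+R^{-1})^{-1}\beta_1.
\end{equation*}
Then $\db\beta_2=\db\beta_1$. The spectral theorem gives $\|\beta_2\|\leq C$ and $\|\db^*\beta_2\|\leq CR^{-1/2}$. Hence $Q(\chi_R\beta_2)\leq C/R$, and Proposition \ref{prop: gap} gives $\|\chi_R\beta_2\|^2\leq C/R$.

Third, put $\beta_3=\chi\beta_2$, where $\chi$ is a cutoff equal to $1$ on $A$ and supported in $N_1A$. By \eqref{eqn: shallow} applied to $\chi_R\beta_2$, we have $\|\db\chi\wedge\beta_2\|_W^2\leq C/R$. Therefore $\|\beta_3\|_{\mathcal{Z}}\leq CR^{-1/2}$. The trace is unchanged, as it depends only on the restriction to $A$.

We fix $R$ so that $CR^{-1/2}\leq 1/2$. Then every form in $\mathcal{Z}$ supported in $N_1A$ can be replaced by another such form with the same trace and at most half the norm. Since $\tr$ is bounded, it vanishes on all these forms. This contradicts Lemma \ref{lem: trace}. \qed

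\subsection{Applications}\label{ssec: applications}

\begin{proof}[Proof of Theorem \ref{thm: volume}]
Let $F$ be admissible of weight $w<n$. By \cite{GHS07} and \cite{Ma} \S 8, for sufficiently divisible $l$ the space $F^l\cdot M_{(n-w)l}(\Gamma)$ consists of $l$-canonical forms on a smooth projective model of $\FG$. Let $Y$ be a $k$-dimensional subvariety through a very general point. Then $F|_Y\not\equiv 0$. The map \eqref{eqn: adjunction} for this model sends the restrictions of these forms injectively to $l$-canonical forms on a desingularization of $Y$. Hence the canonical volume of $Y$ is at least $(n-w)^k\deg Y$, and Theorem \ref{thm: main} gives the lower bound.

The upper bound holds for every $\Gamma$. Let $X\to\FG$ be the cover defined by the neat subgroup acting trivially on $L/3L$. Its degree is bounded in terms of $n$. The Baily-Borel compactification of $X$ is log canonical, and its canonical divisor is an ample Cartier divisor that pulls back to $K_{\bar{X}}+\Delta=n\LL$ (\cite{Mu}). By \cite{Fj} Theorem 1.1, $|l\LL|$ is base point free on $\bar{X}$ for some $l$ depending only on $n$. The intersection of $n-k$ general members is smooth, and its canonical divisor is at most $(n+(n-k)l)\LL$. Its degree and canonical volume are therefore at most $C\deg X$. The images of these intersections cover $\FG$ and satisfy the same bounds.
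\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: K3}]
Here $n=19$. For $d>61$, a cusp form of weight $<19$ vanishing on the ramification divisor is constructed in \cite{GHS07}. It is admissible, since there is no irregular cusp when $d\neq 4$ (\cite{Ma} \S 4.1). By \cite{GHSvol}, $\deg\mathcal{F}_{2d}$ is an absolute constant times $d^{10}\prod_{p|d}(1+p^{-10})$. The product lies between $1$ and $\zeta(10)$, so Theorem \ref{thm: volume} with $k=1$ gives the result.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: quotient}]
Let $B$ be smooth projective of general type and of dimension $p<n$, dominated by $\FG$. After shrinking $\Gamma$ we may assume that it is neat and that $\bar{X}$ is of general type (\cite{AMRT} Chapter IV). Resolve the map to $f\colon X'\to B$. Then $K_{X'}-f^*K_B$ is pseudo-effective by \cite{CP}. Let $H$ be the ample part of a Fujita approximation of $K_B$, and let $Y$ be a component of a very general fiber. On a further modification we have
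\begin{align*}
(n+1)^n\deg X&\geq\vol(K_{X'}+\LL)\geq(f^*H+\LL)^n\\
&\geq H^p\deg Y\geq c_nH^p\deg X.
\end{align*}
Hence $\vol(K_B)\leq(n+1)^n/c_n$.
\end{proof}

\end{document}
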